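\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Breakdown of All Localized Waves in\\ Two-Dimensional Hardening Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Hamiltonian systems of quasilinear wave equations in the plane with a cubic nonlinearity of hardening type. The main example governs anti-plane shear of a strain-stiffening elastic solid. We show that every nonzero compactly supported solution breaks down in finite time, with no condition on the size, sign or symmetry of the data. If the data have energy $E$ and are supported in a disc of radius $R$, the lifespan is at most $CR\exp(CR^2/E)$. This bound holds even for weak solutions whose gradient is H\"older continuous with exponent greater than $1/3$. Breakdown is also obtained for all nonzero Schwartz data.
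\end{abstract}

\section{Introduction.}

This paper concerns the breakdown of solutions $u,v:[0,T]\times\R^2\to\R^m$ of the system
\begin{equation}\label{sys}
u_t=H_v(Z),\qquad v_t=\pa_j H_{F_j}(Z),\qquad (u,v)|_{t=0}=(u_0,v_0).
\end{equation}
Here $Z=(v,F)$, the matrix $F=\nabla u$ has columns $F_j=\pa_ju$, and repeated indices are summed. The energy density $H$ is smooth on an open set $\mathcal U$ which is star-shaped about $0$. We write
$$H(Z)=\tfrac12|Z|^2+V(Z),\qquad G(Z)=Z\cdot H'(Z)-2H(Z),$$
and we assume that the medium is \emph{hardening}:
\begin{itemize}
\item[(A1)] $V=V_4+O(|Z|^5)$ near $0$, where $V_4$ is a quartic form;
\item[(A2)] $G\geq0$ in $\mathcal U$;
\item[(A3)] $V_4(a,-a\otimes\omega)>0$ for all $a\in\R^m\setminus\{0\}$ and all unit vectors $\omega\in\R^2$.
\end{itemize}
Condition (A3) says that the cubic null condition fails with a definite sign.

The basic case is
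\begin{equation}\label{shear}
u_{tt}=\dv\big(\mu(|\nabla u|^2)\nabla u\big),\qquad \mu(0)=1,
\end{equation}
which describes anti-plane shear of a generalized neo-Hookean solid with shear modulus $\mu$ (see \cite{Ho}). For this equation
$$H=\tfrac12v^2+\tfrac12\int_0^{|F|^2}\mu(s)\,ds,\qquad G=\int_0^{|F|^2}s\mu'(s)\,ds,\qquad V_4=\tfrac14\mu'(0)|F|^4,$$
so (A1)--(A3) hold if $\mu'\geq0$ and $\mu'(0)>0$. This includes the cubic law $\mu=1+s$ and the standard models of rubber and soft tissue: Gent's $\mu=(1-bs)^{-1}$, Fung's $\mu=e^{bs}$ and Knowles' $\mu=(1+bs/n)^{n-1}$, with $b>0$ and $n>1$.

In one space dimension, singularity formation for localized waves goes back to P. Lax \cite{La}, F. John \cite{J1}, and S. Klainerman and A. Majda \cite{KM}. In higher dimensions waves decay as they spread, and one asks whether all of them must nevertheless break. John \cite{J2} showed that this is so for the model $u_{tt}-\Delta u=u_t^2$ in $\R^3$, and he treated quasilinear variants under a sign condition on the data. It is also true for a gas surrounded by vacuum, where the support cannot move \cite{MUK}.

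Around a nondegenerate state, the known results for the equations of continuum mechanics restrict the data. T. Sideris \cite{S1,S2} imposed lower bounds on certain averages of the data. S. Alinhac \cite{Al} proved blow up for cubic scalar equations in the plane, for small data satisfying a generic condition. The geometric theory of D. Christodoulou \cite{Ch} and its extensions to short pulses \cite{MY,DXY} start from a prepared compression. Recently S. Klainerman, Q. Wang, S. Yang and P. Yu \cite{KWYY} removed every restriction except smallness for compactly supported irrotational perturbations of a three-dimensional gas. They suggest that the same should hold for other equations of continuum mechanics in dimensions two and three. For hardening media in the plane we prove that breakdown is inevitable without smallness. To our knowledge this is new even for \eqref{shear} with $\mu=1+s$.

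In section \ref{compact} we treat compactly supported data and obtain a lifespan bound of the optimal order. The argument combines C. Morawetz's dilation multiplier \cite{Mo} with the pointwise identity
\begin{equation}\label{point}
H+v\cdot u_r=V+\tfrac12|N|^2,\qquad N=F+v\otimes\omega,\quad r=|x|,\quad\omega=x/r.
\end{equation}
(For the use of this multiplier in semilinear blow up problems see \cite{KSV}.) In a hardening medium the dilation charge decreases at the rate $\frac32\int G$. As in \cite{S1,S2}, regularity confines the wave to the cone of the rest state, and then \eqref{point} bounds the charge from below. The same identity keeps most of the energy within a fixed distance of the front. This forces $\int G\geq c/t$, which is not integrable in time.

In section \ref{tails} we remove the assumption of compact support, by controlling the tail of the solution for longer than the main part can survive. The appendix extends the result of section \ref{compact} to other dimensions and powers. The method does not describe the singularity. Since it relies on the sign in (A2), it does not apply to softening media or to gas dynamics.

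The only conserved quantity that we use is the energy
$$E=\int_{\R^2}H(Z(t,x))\,dx.$$

\section{Blow up for all compactly supported data.}\label{compact}

We call $(u,v)$ a \emph{regular solution} on $[0,T]$ if $u\in C^1$, the function $Z:[0,T]\times\R^2\to\mathcal U$ is continuous, \eqref{sys} holds in the sense of distributions, and for some $\alpha\in(1/3,1]$ the function $Z$ is locally $C^\alpha$ in $x$, uniformly in $t$. Classical solutions are regular. This section is devoted to the following theorem.

\begin{thm}\label{main}
Assume (A1)--(A3). There are constants $C_1,C_2$, depending only on $H$, with the following property. If $(u,v)$ is a regular solution on $[0,T]$ whose data are supported in $\{|x|\leq R\}$ and are not identically zero, then
\begin{equation}\label{life}
T\leq C_1R\exp\Big(\frac{C_2R^2}{E}\Big).
\end{equation}
In particular, zero is the only global regular solution with compactly supported data.
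\end{thm}

Proof: We begin with some consequences of the hypotheses. Since $\frac{d}{ds}\big(s^{-2}V(sZ)\big)=s^{-3}G(sZ)$, we have
\begin{equation}\label{ray}
\frac{V(Z)}{|Z|^2}=\int_0^{|Z|}G\Big(s\frac{Z}{|Z|}\Big)\frac{ds}{s^3}\geq0.
\end{equation}
Hence $H\geq\frac12|Z|^2$, and nonzero data have $E>0$. Next, $G=2V_4+O(|Z|^5)$. By (A3) and compactness there are $\kappa>0$ and $\delta\in(0,1)$ such that the ball $\{|Z|\leq\delta\}$ lies in $\mathcal U$, and for every unit vector $\omega$
\begin{equation}\label{cone}
G(Z)\geq\kappa|Z|^4\qquad\text{if }|Z|\leq\delta\text{ and }|F+v\otimes\omega|\leq\delta|Z|.
\end{equation}
Let $\Phi_j=H_v\cdot H_{F_j}$. Reducing $\delta$, we may also assume that for $|Z|\leq\delta$
\begin{equation}\label{small}
H\leq|Z|^2,\qquad \tfrac12\leq H''\leq2,\qquad|\Phi|\leq\tfrac12|H'|^2\leq(1+C|Z|^2)H.
\end{equation}

Define the dilation density and its flux by
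$$P=tH+v\cdot\big(ru_r+\tfrac12u\big),\qquad
\Psi_j=t\Phi_j+\big(ru_r+\tfrac12u\big)\cdot H_{F_j}+x_j(v\cdot H_v-H).$$
The first lemma follows from the commutator argument of \cite{CET} (see \cite{GMS} for general systems).

\begin{lemma}\label{laws}
Every regular solution satisfies, in the sense of distributions,
\begin{equation}\label{local}
\pa_tH=\dv\Phi,\qquad \pa_tP=\dv\Psi-\tfrac32G.
\end{equation}
\end{lemma}

Proof of lemma \ref{laws}: Put $A=H'(Z)=(a,b_1,b_2)$, and let a superscript $\ep$ denote mollification in $x$. The equations $u^\ep_t=a^\ep$ and $v^\ep_t=\pa_jb_j^\ep$ hold classically. Together with $\pa_jF_k^\ep=\pa_kF_j^\ep$ they give
\begin{align*}
A^\ep\cdot\pa_tZ^\ep&=\pa_j(a^\ep\cdot b_j^\ep),\\
\pa_t(v^\ep\cdot F_k^\ep)&=\pa_j(F_k^\ep\cdot b_j^\ep)+\pa_k(v^\ep\cdot a^\ep)-A^\ep\cdot\pa_kZ^\ep,\\
\pa_t(v^\ep\cdot u^\ep)&=\pa_j(u^\ep\cdot b_j^\ep)+v^\ep\cdot a^\ep-F_j^\ep\cdot b_j^\ep.
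\end{align*}
On compact sets $\nabla Z^\ep$ and $\nabla A^\ep$ are $O(\ep^{\alpha-1})$, and by the equations so is $\pa_tZ^\ep$. If we expand $H'(Z(x-y))$ about $Z^\ep(x)$ and average in $y$, the linear term vanishes, so $A^\ep-H'(Z^\ep)=O(\ep^{2\alpha})$. Therefore
$$A^\ep\cdot\pa Z^\ep=\pa\big(H(Z^\ep)\big)+O(\ep^{3\alpha-1}),\qquad\pa\in\{\pa_t,\pa_1,\pa_2\}.$$
Letting $\ep\to0$ we obtain the first law in \eqref{local}, and also
\begin{align*}
\pa_t(v\cdot F_k)&=\pa_j(F_k\cdot H_{F_j})+\pa_k(v\cdot H_v-H),\\
\pa_t(v\cdot u)&=\pa_j(u\cdot H_{F_j})+v\cdot H_v-F\cdot H_F.
\end{align*}
We multiply these three laws by $t$, $x_k$ and $\frac12$ respectively and add them. The result is
$$\pa_tP-\dv\Psi=H-F\cdot H_F-2(v\cdot H_v-H)+\tfrac12(v\cdot H_v-F\cdot H_F)=-\tfrac32G.$$
\eop

All the densities and fluxes in \eqref{local} are continuous, so these laws may be integrated over truncated cones and cylinders. We claim that
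\begin{equation}\label{support}
u=v=0\qquad\text{for }|x|>R+t.
\end{equation}
Take a point with $|x_0|>R+t_0$, and choose $c>1$ with $|x_0|>R+ct_0$. Let $Q_t=\{|x-x_0|\leq c(t_0-t)\}$, so that $Z(0,\cdot)=0$ on $Q_0$. Let $t_1\leq t_0$ be the largest time such that $Z(t,\cdot)=0$ on $Q_t$ for all $t\leq t_1$. If $t_1<t_0$, then \eqref{small} and uniform continuity give $|\Phi|\leq cH$ on $Q_t$ for $t$ slightly larger than $t_1$. For such $t$ the integral $\int_{Q_t}H$ is nonincreasing, hence zero, contrary to the choice of $t_1$. Thus $Z(t_0,x_0)=0$, and \eqref{support} follows from $u_t=H_v(Z)$.

Consequently $E$ is conserved and
\begin{equation}\label{charge}
\int P(t)\,dx+\frac32\int_0^t\!\!\int G\,dx\,ds=\int P(0)\,dx.
\end{equation}
We now bound the first term from below.

\begin{lemma}\label{coercive}
At a fixed time, suppose that $u\in C^1\cap L^2$ and $\int(1+r)H\,dx<\infty$. Then
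$$\int P\,dx\geq\int\Big((t-r)H+r\big(V+\tfrac14|N|^2\big)\Big)dx.$$
\end{lemma}

Proof of lemma \ref{coercive}: Identity \eqref{point} is the expansion $|N|^2=|Z|^2+2v\cdot u_r$. It gives
$$P=(t-r)H+r\big(V+\tfrac12|N|^2\big)+\tfrac12v\cdot u.$$
We have $v=N\omega-u_r$, and an integration by parts gives $-\int u_r\cdot u\,dx=\frac12\int|u|^2r^{-1}dx$. Hence
$$\int\Big(\frac r4|N\omega|^2+\frac12v\cdot u\Big)dx=\int\frac r4\Big|N\omega+\frac ur\Big|^2dx\geq0.$$
Since $|N\omega|\leq|N|$, the lemma follows. \eop

At $t=0$, another integration by parts shows that
$$\|ru_r+\tfrac12u\|_{L^2}^2=\|ru_r\|_{L^2}^2-\tfrac34\|u\|_{L^2}^2\leq R^2\|\nabla u\|_{L^2}^2.$$
Thus $\int P(0)\,dx\leq R\|v_0\|_{L^2}\|\nabla u_0\|_{L^2}\leq RE$. Adding $RE$ to both sides of \eqref{charge}, and using lemma \ref{coercive} and \eqref{support}, we find for $0\leq t\leq T$
\begin{equation}\label{key}
\int\Big(|t+R-r|\,H+r\big(V+\tfrac14|N|^2\big)\Big)dx+\frac32\int_0^t\!\!\int G\,dx\,ds\leq2RE.
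\end{equation}
Every term on the left is nonnegative. The next lemma, which uses neither the equations nor the support condition, completes the proof of the theorem.

\begin{lemma}\label{finish}
Let $Z:[0,T]\times\R^2\to\mathcal U$ be continuous. Suppose that $\int H\,dx=E>0$ and that \eqref{key} holds for all $t\in[0,T]$. Then \eqref{life} holds with
$$C_1=8K+8,\qquad C_2=\frac{512\pi}{3\kappa},\qquad\text{where}\quad K=1+\frac2{\delta^2}+\frac1{\kappa\delta^2}.$$
\end{lemma}

Proof of lemma \ref{finish}: We may assume that $T>C_1R$. Fix $t\in[(C_1-1)R,T]$ and consider the sets
\begin{align*}
\Sigma&=\{x:\ |t+R-r|\leq8R\},\\
\Sigma^1&=\{x\in\Sigma:\ |Z|\leq\delta,\ |N|\leq\delta|Z|\},\qquad\Sigma^2=\Sigma\setminus\Sigma^1.
\end{align*}
The annulus $\Sigma$ has area $32\pi R(t+R)$. By \eqref{key}, the energy outside it is at most $E/4$.

On $\Sigma^2$ we have $H\leq K(V+\frac14|N|^2)$. Indeed, if $|N|>\delta|Z|$ then $H\leq V+|N|^2/(2\delta^2)$. Otherwise $|N|\leq\delta|Z|$ and $|Z|>\delta$. In that case \eqref{ray} and \eqref{cone} give $V\geq\frac12\kappa\delta^2|Z|^2$, so that $H\leq(1+\kappa^{-1}\delta^{-2})V$. Since $r\geq t-7R\geq8KR$ on $\Sigma$, inequality \eqref{key} implies
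$$\int_{\Sigma^2}H\,dx\leq\frac1{8R}\int r\big(V+\tfrac14|N|^2\big)dx\leq\frac E4.$$

It follows that $\int_{\Sigma^1}|Z|^2dx\geq\int_{\Sigma^1}H\,dx\geq E/2$. By \eqref{cone} and the Cauchy--Schwarz inequality,
$$\int G\,dx\geq\kappa\int_{\Sigma^1}|Z|^4dx\geq\frac{\kappa E^2}{128\pi R(t+R)}.$$
We integrate in time and use \eqref{key} once more:
$$\frac{3\kappa E^2}{256\pi R}\log\frac{T+R}{C_1R}\leq2RE.$$
This gives \eqref{life}. \eop

\begin{rem}
If $H''>0$, the system for $Z$ is symmetrizable hyperbolic, and smooth compactly supported data have a unique maximal smooth solution. If its lifespan $T^*$ is finite, then as $t\to T^*$ either $\|\nabla Z\|_{L^\infty}$ is unbounded or $Z$ leaves every compact subset of $\mathcal U$ \cite[Chapter 2]{Ma}. Theorem \ref{main} shows that $T^*<\infty$ for all nonzero data. When $\mathcal U$ is the whole space, \eqref{support} shows that $\|\nabla Z\|_{L^\infty}$ is unbounded in either case.
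\end{rem}

\begin{rem}
For data $\ep(u_0,v_0)$ with $\ep$ small, \eqref{life} reads $T\leq\exp(C\ep^{-2})$. This order is optimal, because smooth compactly supported data of size $\ep$ for \eqref{shear} have lifespan at least $\exp(c\ep^{-2})$ \cite{Ko,LZ}. If $\mu'(0)=0$, the nonlinearity is at least quintic and such solutions are global \cite{LZ}. Thus, among the laws with $\mu'\geq0$, equation \eqref{shear} has a nonzero global smooth solution with compactly supported data if and only if $\mu'(0)=0$.
\end{rem}

\begin{rem}
Maxwell's equations for fields independent of $x_3$ take the form \eqref{sys} with $m=2$, if we set
$$\mathbf B=(\pa_2u^1,-\pa_1u^1,v^2),\qquad\mathbf D=(\pa_2u^2,-\pa_1u^2,-v^1).$$
The self-defocusing energy $H=\frac12|\mathbf B|^2+\frac12|\mathbf D|^2+\chi|\mathbf D|^4$, $\chi>0$, is hardening. Indeed, $G=2\chi|\mathbf D|^4$, and $|\mathbf D|=|a|$ at the state $(a,-a\otimes\omega)$. The theorem therefore applies to arbitrary polarizations.
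\end{rem}

\begin{rem}
The theorem also holds for classical solutions outside a smooth obstacle in $\{|x|<R\}$ which is star-shaped about the origin, with $u=0$ on its boundary. Let $\nu$ be the normal pointing into the obstacle. On the boundary $H_v=0$ and $F=\pa_\nu u\otimes\nu$, so $\Phi=0$ and $\Psi\cdot\nu=(x\cdot\nu)(G+H)\leq0$. Hence \eqref{charge} holds with $\leq$ in place of equality, and the rest of the proof is unchanged.
\end{rem}

\section{Blow up without compact support.}\label{tails}

In this section we allow the data to have tails. Let $\Theta$ be the rotation field acting on states,
$$\Theta(v,F_1,F_2)=(\pa_\theta v,\ \pa_\theta F_1+F_2,\ \pa_\theta F_2-F_1),\qquad\pa_\theta=x_1\pa_2-x_2\pa_1.$$
We write $\Gamma^I$ for a product of $|I|$ operators taken from $\{\pa_1,\pa_2,\Theta\}$, and $Z_0=(v_0,\nabla u_0)$.

\begin{thm}\label{schwartz}
Assume (A1)--(A3). Let $(u_0,v_0)$ be smooth and not identically zero, with $Z_0$ taking values in $\mathcal U$ and
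\begin{equation}\label{decay}
\int\Big(|u_0|^2+(1+r^2)\sum_{|I|\leq4}|\Gamma^IZ_0|^2\Big)dx<\infty.
\end{equation}
Then \eqref{sys} has no $C^\infty$ solution on $[0,\infty)\times\R^2$. In particular this holds for all nonzero Schwartz data.
\end{thm}

Proof: Suppose that such a solution exists. We assume nothing about its behavior at spatial infinity. The following substitute for \eqref{support} is an exterior version of the vector field estimates of \cite{Kl}.

\begin{lemma}\label{exterior}
There is $\eta>0$, depending only on $H$, with the following property. Let $R,\Lambda\geq1$ satisfy
\begin{equation}\label{tail}
\sum_{|I|\leq4}\int_{r\geq R}|\Gamma^IZ_0|^2dx\leq\frac\eta\Lambda,
\end{equation}
and put
$$T=R(e^\Lambda-1),\qquad\varrho(t)=R+t+\frac1\Lambda\log\Big(1+\frac tR\Big).$$
Then for $0\leq t\leq T$ we have $|Z|\leq\delta$ in $\{r\geq\varrho(t)\}$, and
\begin{equation}\label{moment}
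\int_{r\geq\varrho(t)}(1+r-\varrho(t))H\,dx\leq\int rH(Z_0)\,dx.
\end{equation}
\end{lemma}

Proof of lemma \ref{exterior}: The constants $C$ below depend only on $H$. The system for $Z$ is
$$Z_t=B_j\pa_j\big(Z+V'(Z)\big),\qquad B_1(a,b_1,b_2)=(b_1,a,0),\quad B_2(a,b_1,b_2)=(b_2,0,a).$$
The matrices $B_j$ are symmetric, $\|\omega_jB_j\|=1$, and $B_j\pa_j$ commutes with $\pa_1$, $\pa_2$ and $\Theta$. Put
$$S=H''(Z),\qquad Y^I=\Gamma^IZ,\qquad M=\sum_{|I|\leq2}|Y^I|,$$
and consider a region where $M\leq\delta$. For $|I|\leq4$ we have
$$\pa_tY^I=B_jS\,\pa_jY^I+f^I.$$
Since $V'=O(|Z|^3)$, each term of $f^I$ is a smooth function of $Z$ times a product of at least three components of the $Y^J$. The orders $|J|$ in such a product are at most $4$ and their sum is at most $5$, so at most one of them exceeds $2$. Hence
$$|f^I|\leq CM^2\sum_{|J|\leq4}|Y^J|,\qquad\text{and also}\qquad|S-\mathrm{Id}|+|\pa_tS|+|\nabla S|\leq CM^2.$$
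It follows that $h=\sum_{|I|\leq4}Y^I\cdot SY^I$ and $\phi_j=\sum_{|I|\leq4}SY^I\cdot B_jSY^I$ satisfy
\begin{equation}\label{high}
|\pa_th-\dv\phi|\leq CM^2h,\qquad|\phi|\leq(1+CM^2)h.
\end{equation}

Take $L\geq\varrho(T)+2T+1$, and set
$$D_t=\{\varrho(t)\leq r\leq L-2t\},\qquad\mathcal E(t)=\sum_{|I|\leq4}\int_{D_t}|Y^I|^2dx.$$
The annulus $D_t$ has width and inner radius at least $1$. The one-dimensional Sobolev inequality, applied in $\theta$ and on a unit interval in $r$, gives
$$r|g(x)|^2\leq C\int_{D_t}\big(|g|^2+|\pa_rg|^2+|\pa_\theta g|^2+|\pa_r\pa_\theta g|^2\big)dx,\qquad x\in D_t.$$
Therefore $M^2\leq C\mathcal E(t)/(R+t)$ on $D_t$.

We have $\mathcal E(0)\leq\eta/\Lambda$. As long as $\mathcal E\leq8\eta/\Lambda$ and $\eta$ is small, the last bound yields
$$M^2\leq\frac{C\eta}{\Lambda(R+t)}\leq\delta^2,\qquad1+CM^2\leq1+\frac1{\Lambda(R+t)}=\varrho'(t)\leq2.$$
By \eqref{high}, both boundary circles then contribute nonpositive terms to $\frac d{dt}\int_{D_t}h$. Gronwall's inequality and $\frac12\leq S\leq2$ give
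$$\mathcal E(t)\leq4\mathcal E(0)\exp\Big(\frac{C\eta}\Lambda\log\Big(1+\frac TR\Big)\Big)\leq4e^{C\eta}\frac\eta\Lambda<\frac{8\eta}\Lambda.$$
By continuity these estimates hold on all of $[0,T]$.

In particular $|\Phi|\leq\varrho'H\leq2H$ on $D_t$, by \eqref{small}. With $w=1+r-\varrho(t)$ we obtain
$$\pa_t(wH)-\dv(w\Phi)=-\varrho'H-\omega\cdot\Phi\leq0.$$
The boundary terms are again nonpositive, so $\int_{D_t}wH$ is nonincreasing. Since $w\leq r$ at $t=0$, the lemma follows on letting $L\to\infty$. \eop

Let $E>0$ be the initial energy and choose
$$\Lambda=\Big(\frac{4C_2}E+1\Big)R^2.$$
By \eqref{decay}, the left side of \eqref{tail} is $o(R^{-2})$, so lemma \ref{exterior} applies for all large $R$.

On $[0,T]\times\R^2$ the function $Z$ then stays in a compact subset of $\mathcal U$, and $\int(1+r)H\,dx$ is bounded in time. On that compact set $|H'(Z)|\leq C|Z|$, so $u=u_0+\int_0^tH_v\,ds$ is bounded in $L^2$. Hence $H,P,G,\Phi$ and $\Psi$ are integrable in $x$, with bounds uniform on $[0,T]$. Testing \eqref{local} with expanding cutoffs, we see that $E$ is conserved and that \eqref{charge} holds. Lemma \ref{coercive} also applies at each time.

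For $t\leq T$ we have $\varrho(t)\leq t+R+1\leq t+2R$. Thus \eqref{moment} gives
$$\int|t+2R-r|\,H\,dx\leq\int(t-r)H\,dx+2RE+2\int rH(Z_0)\,dx.$$
Combining this with \eqref{charge} and lemma \ref{coercive}, we get
\begin{multline*}
\int\Big(|t+2R-r|\,H+r\big(V+\tfrac14|N|^2\big)\Big)dx+\frac32\int_0^t\!\!\int G\,dx\,ds\\
\leq2RE+\int\big(P(0)+2rH(Z_0)\big)dx.
\end{multline*}
The last integral does not depend on $R$, so the right side is at most $4RE$ when $R$ is large. This is \eqref{key} with $2R$ in place of $R$. Lemma \ref{finish} now yields
$$e^{\Lambda}-1\leq2C_1\exp\Big(\frac{4C_2R^2}E\Big)=2C_1e^{\Lambda-R^2},$$
which is false for large $R$. \eop

\begin{rem}
Some localization is necessary. For the version of \eqref{shear} with $u\in\R^2$, which is hardening under the same conditions on $\mu$, the circularly polarized wave
$$u=a\big(\cos(x_1-ct),\ \sin(x_1-ct)\big),\qquad c^2=\mu(a^2),$$
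is a bounded global smooth solution.
\end{rem}

\section{Appendix}

Here we extend theorem \ref{main} to the system \eqref{sys} in $\R^d$, $d\geq1$, with nonlinearities of any order. We replace (A1)--(A3) by the following assumptions: $H\in C^2(\mathcal U)$, $V=o(|Z|^2)$ near $0$, $G\geq0$, and \eqref{cone} holds with $|Z|^q$ in place of $|Z|^4$ for some $q>2$.

\begin{thm}\label{dim}
There is a constant $C$, depending only on $H$, $q$ and $d$, with the following property. Let $(u,v)$ be a solution on $[0,T]$, $T\geq CR$, with $Z\in C^1$ and with nonzero data supported in $\{|x|\leq R\}$. Then
$$\int_C^{T/R}s^{-(d-1)(q-2)/2}\,ds\leq C\Big(\frac{R^d}E\Big)^{(q-2)/2}.$$
\end{thm}

Proof: Since $|\Phi|\leq(1+o(1))H$ near $0$, the proof of \eqref{support} is unchanged. Put $k=(d-1)/2$, and replace $\frac12u$ by $ku$ in $P$ and $\Psi$. The three laws in the proof of lemma \ref{laws} now follow from the chain rule, and they give
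$$\pa_tP-\dv\Psi=H-F\cdot H_F-d(v\cdot H_v-H)+k(v\cdot H_v-F\cdot H_F)=-\frac{d+1}2G.$$
The two integrations by parts of section \ref{compact} become
\begin{gather*}
\int\Big(\frac r4|N\omega|^2+k\,v\cdot u\Big)dx=\int\frac r4\Big|N\omega+\frac{2ku}r\Big|^2dx,\\
\|ru_r+ku\|_{L^2}^2=\|ru_r\|_{L^2}^2-k(d-k)\|u\|_{L^2}^2.
\end{gather*}
So \eqref{key} holds with $\frac{d+1}2$ in place of $\frac32$.

We repeat the proof of lemma \ref{finish}, with $\delta$ so small that $H\leq|Z|^2$ for $|Z|\leq\delta$. When $|N|\leq\delta|Z|$ and $|Z|>\delta$, formula \eqref{ray} now gives $V\geq\kappa\delta^{q-2}|Z|^2/(q-2)$, which changes only the value of $K$. Thus $\int_{\Sigma^1}|Z|^2dx\geq E/2$ for $t\geq CR$. As $|\Sigma|\leq CRt^{d-1}$, H\"older's inequality gives
$$\int G\,dx\geq cE^{q/2}\big(Rt^{d-1}\big)^{1-q/2}.$$
The time integral of the left side is at most $2RE$. The substitution $t=Rs$ finishes the proof. \eop

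\begin{rem}
For the equation
$$u_{tt}=\Delta u+\dv\big(|\nabla u|^{p-1}\nabla u\big)$$
we have $q=p+1$. By theorem \ref{dim}, every nonzero compactly supported classical solution breaks down if $p>1$ and $(d-1)(p-1)\leq2$. This includes $p=2$ in three dimensions. For arbitrary $d$ and $q$, the theorem shows that all data with $E/R^d$ sufficiently large break down within a time of order $R$.
\end{rem}

\end{document}
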